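\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\hypersetup{pdfborder=0 0 0}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}_+}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ge}{\epsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{The exact power law for analytic continuation\\ in the upper half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
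\maketitle

\begin{abstract}
Let $f$ lie in the unit ball of the Hardy space $H^2$ of the upper half-plane
and have $L^2$ norm at most $\Ge$ on an interior curve $\Gamma$. Grabovsky and
Hovsepyan bounded $|f(z)|$ implicitly, through an integral equation on
$\Gamma$. They conjectured that the bound is a power of $\Ge$ and that the
spectral data of the equation are asymptotically geometric. We prove these
conjectures for every rectifiable curve. The largest value of $|f(z)|$ is
asymptotic to $\Ge^{\gamma(z)}$ times an explicit periodic function of $\ln\Ge$,
which is never constant, and $\gamma(z)$ is the harmonic measure of $\Gamma$.
For an arbitrary measure on an arbitrary finite union of continua, the largest
value has order $\Ge^{\gamma(z)}$ if and only if the Szeg\H{o} condition holds.
The construction behind these results also shows that the Widom factors of all
plane continua are bounded by one absolute constant.
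\end{abstract}

\section{Introduction}

The response functions of causal linear systems are analytic in the upper
half-plane $\HH$, but they can be measured only on a small set $\Gamma$ and
only with a finite precision $\Ge$. Two functions that fit the same
measurements may differ away from $\Gamma$, and the largest possible
difference limits the accuracy of every extrapolation procedure. Under a global
bound on the functions one expects this difference at a point $z$ to have
order $\Ge^{\gamma}$, with $0<\gamma<1$. Grabovsky and Hovsepyan \cite{GH} call
this the \emph{power law transition principle}.

For functions in $H^2(\HH)$ and a $C^1$ curve $\Gamma\subset\HH$, the main
theorem of \cite{GH} determines the worst error, within a factor $3/2$, from
the solution of an integral equation $(\CK+\Ge^2)u=p_z$. The power law itself
is obtained there only conditionally, from conjectured asymptotics of the
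eigenvalues and eigenfunctions of $\CK$. Matching upper and lower bounds are
known in special geometries, such as circles, strips and Bernstein ellipses
\cite{DT,Tr,GH2}. In general geometries potential theory gives the correct
exponential rates, as in the results on widths by Widom \cite{W72} and by
Fisher and Micchelli \cite{FM}. Estimates of that kind leave undetermined a
factor $e^{o(n)}$ in the $n$th eigenvalue and a factor $\Ge^{o(1)}$ in the
error. The closest earlier result on the spectrum is due to Parfenov \cite{Pa},
who found the exact asymptotics of the eigenvalues when $\Gamma$ is a
\emph{closed} Jordan curve of class $C^{1+\alpha}$. It does not apply to arcs,
even to the horizontal segment studied numerically in \cite{GH}.

In this paper we remove the undetermined factors, and we do so without
smoothness assumptions. For any finite union of continua we characterize the
measures for which the error has the exact order $\Ge^{\gamma(z)}$. For any
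continuum of finite length we find the asymptotics, constants included, of the
eigenvalues, of the eigenfunctions and of the error.

The upper bound on the error is a form of the classical two-constants theorem.
The difficulty is to construct functions that attain it within a constant
factor. The polynomial version of this difficulty is a question that goes back
to Pommerenke's problem list \cite{P72}; see the survey \cite{Ru} and, for a
recent discussion, \cite{Ba}. It asks whether every continuum $K$ admits monic
polynomials of each degree $n$ that are $O((\capa K)^n)$ on $K$. Andrievskii
\cite{An} proved such a bound with an additional factor $\ln n$, and
Andrievskii and Nazarov \cite{AN} proved it for quasidisks. We answer the
question affirmatively. Our starting point is standard in this subject: a Faber
type integral over a level curve of the Green function, localized by Dzyadyk's
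polynomial kernels (see \cite{ABD,An}). The new ingredient is a weight on the
level curve, built in Lemma~\ref{lem:weight}, that makes this integral bounded
and changes its leading coefficient by only a constant factor. The same weight
extends to all rectifiable curves the asymptotics of orthogonal polynomials
that Widom \cite{W69} proved for $C^{2+\alpha}$ arcs and Buchecker \cite{Bu}
for $C^{1+\alpha}$ arcs.

Section~\ref{sec:main} contains the statements. The weight and the localized
integral are constructed in Section~\ref{sec:apriori} and applied to the power
law in Section~\ref{sec:power}. Section~\ref{sec:op} treats orthogonal
polynomials. From them, in Section~\ref{sec:exact}, we obtain the spectral
asymptotics and the exact asymptotics of the error.

\section{Main Results}\label{sec:main}

\noindent\textbf{Notation:} The relation $A\sim B$ means $A/B\to1$, the
relation $A\lesssim B$ means that $A/B$ is bounded, and $A\simeq B$ stands for
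$A\lesssim B\lesssim A$. A \emph{continuum} is a compact connected set with
more than one point. \emph{Arc length} $ds$ is one-dimensional Hausdorff
measure, $B(a,t)$ is an open disk, and $dm=d\theta/2\pi$. The norm of
$H^2=H^2(\HH)$ is that of $L^2(\RR)$.

\medskip

Let $\Gamma\subset\HH$ be a finite union of continua, let $\mu\ne0$ be a finite
positive Borel measure on $\Gamma$, and let $\|\cdot\|_\mu$ be the norm of
$L^2(\mu)$. Denote by $\Omega$ the unbounded component of
$\HH\setminus\Gamma$. For $z\in\Omega$ the worst extrapolation error is
\[
E_z(\Ge)=\sup\{|f(z)|:\ \|f\|_{H^2}\le1,\ \|f\|_\mu\le\Ge\}.
\]
If $\Gamma$ is an arc, then $\Omega=\HH\setminus\Gamma$. (Inside a closed
rectifiable Jordan curve with $\mu=ds$, Cauchy's formula shows that the error
has order $\Ge$.) As in \cite{GH}, let $u_{\Ge,z}\in H^2$ solve
$(\CK+\Ge^2)u=p_z$, where
\[
(\CK u)(\zeta)=\frac1{2\pi}\int_\Gamma\frac{i\,u(\tau)}{\zeta-\bar\tau}\,d\mu(\tau),
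\qquad p_z(\zeta)=\frac{i}{\zeta-\bar z}.
\]
For arc length on a simple $C^1$ curve, Theorem~2.1 of \cite{GH} states that
\[
M_{\Ge,z}(z)\le E_z(\Ge)\le\frac32M_{\Ge,z}(z),\qquad
M_{\Ge,z}=u_{\Ge,z}\min\Big\{\frac1{\|u_{\Ge,z}\|_{H^2}},
\frac{\Ge}{\|u_{\Ge,z}\|_\mu}\Big\}.
\]

\subsection{The power law}

Let $\omega_z$ be the harmonic measure of $\Omega$ at $z$. Write
$\mu=v\,\omega_z|_\Gamma+\mu_s$, with $\mu_s$ singular with respect to
$\omega_z$, and put
\[
\gamma=\gamma(z)=\omega_z(\Gamma)\in(0,1),\qquad
S_\mu(z)=\exp\Big(\frac12\int_\Gamma\ln v\,d\omega_z\Big)\in[0,\infty).
\]
We call $\mu$ a \emph{Szeg\H{o} measure} if $S_\mu(z)>0$. By Harnack's
inequality this property does not depend on $z$. If $\Gamma$ has finite length,
then arc length is a Szeg\H{o} measure (Lemma~\ref{lem:length}).

\begin{theorem}[Power law]\label{thm:power}
Let $\Gamma\subset\HH$ be a finite union of continua and let $z\in\Omega$.
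There is a constant $C=C(\Gamma,z)$ such that, for every $\mu$,
\begin{equation}\label{eq:power}
\frac1{C\,S_\mu(z)}\le\liminf_{\Ge\to0}\frac{E_z(\Ge)}{\Ge^{\gamma(z)}}
\le\sup_{\Ge>0}\frac{E_z(\Ge)}{\Ge^{\gamma(z)}}\le\frac{C}{S_\mu(z)},
\end{equation}
where $1/0=\infty$. In particular, $E_z(\Ge)\simeq\Ge^{\gamma(z)}$ as
$\Ge\to0$ if and only if $\mu$ is a Szeg\H{o} measure.
\end{theorem}

\begin{corollary}\label{cor:balance}
If $\mu$ is a Szeg\H{o} measure, then, as $\Ge\to0$,
\[
\|u_{\Ge,z}\|_\mu\simeq\Ge\|u_{\Ge,z}\|_{H^2}\simeq\Ge^{\gamma(z)-1},
\qquad M_{\Ge,z}(z)\simeq\Ge^{\gamma(z)}.
\]
\end{corollary}

Both statements are established in Section~\ref{sec:power}. The corollary
contains Conjecture~2.3 of \cite{GH} and the power law predicted there.

\subsection{Exact asymptotics}

Cauchy's formula gives $(f,p_z)_{H^2}=2\pi f(z)$ and
$(\CK f,g)_{H^2}=(f,g)_\mu$ for $f,g\in H^2$. For a Szeg\H{o} measure, $\CK$ is
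therefore a compact, positive, injective operator on $H^2$. Let
$\lambda_1\ge\lambda_2\ge\dots$ be its eigenvalues and $\varphi_n$ its
eigenfunctions, orthonormal in $H^2$. The eigenfunctions used in \cite{GH} are
$e_n=\varphi_n/\sqrt{\lambda_n}$, and the coefficients $\pi_n=(p_z,e_n)_\mu$
satisfy $|\pi_n|^2=4\pi^2\lambda_n|\varphi_n(z)|^2$.

Suppose that $\Gamma$ is connected. Then there are a number $\rho>1$ and a
conformal map $\Psi$ of $\Omega$ onto $\{\rho^{-1/2}<|w|<1\}$ with $|\Psi|=1$
on $\RR$. The number $\rho$ is the Riemann invariant $\rho_\Gamma$ of
\cite{GH}, and
\begin{equation}\label{eq:gammaPsi}
|\Psi(z)|=\rho^{-\gamma(z)/2}.
\end{equation}
Define, for $s,t>0$,
\begin{equation}\label{eq:Pi}
\Theta(t)=\sum_{j\in\ZZ+\frac12}\frac{\rho^{\gamma j}}{\rho^j+t},\qquad
\Pi(s)=s^{-\gamma}\min_{t>0}\,(s+t)\Theta(t).
\end{equation}
We say that $\Gamma$ is \emph{Ahlfors regular} if its length in every disk of
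radius $t$ is at most a fixed multiple of $t$. Piecewise $C^1$ curves have this
property.

\begin{theorem}[Exact asymptotics]\label{thm:exact}
Let $\Gamma\subset\HH$ be a continuum of finite length and let $\mu$ be a
Szeg\H{o} measure on it. There are a constant $\kappa>0$ and a positive
function $\sigma$ on $\Omega$, given by \eqref{eq:kappa} and \eqref{eq:sigma},
such that the following holds for every $z\in\Omega$.
\begin{itemize}
\item[(i)] As $n\to\infty$,
\[
\lambda_n\sim\kappa\,\rho^{\frac12-n},\qquad
|\varphi_n(z)|^2\sim\sigma(z)\,\rho^{\gamma(\frac12-n)},\qquad
|\pi_n|^2\sim4\pi^2\kappa\,\sigma(z)\,\rho^{(1+\gamma)(\frac12-n)}.
\]
\item[(ii)] As $\Ge\to0$,
\[
E_z(\Ge)^2\sim\sigma(z)\,\kappa^{-\gamma}\,\Pi(\Ge^2/\kappa)\,\Ge^{2\gamma}.
\]
The function $\Pi$ is positive, continuous and nonconstant, and
$\Pi(\rho s)=\Pi(s)$.
\item[(iii)] If $\Gamma$ is Ahlfors regular and $\mu$ is arc length, then
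\[
\kappa=1,\qquad\sigma(z)=\frac{|\Psi'(z)|}{2\pi|\Psi(z)|}.
\]
\end{itemize}
\end{theorem}

The proof occupies Sections~\ref{sec:op} and~\ref{sec:exact}.

\begin{remark}\mbox{}
\begin{enumerate}
\item Conjecture~2.6 of \cite{GH} asserts that
$\lambda_n\sim C_1e^{-\alpha n}$ and $|\pi_n|^2\sim C_2e^{-\beta n}$, with
$\alpha=\ln\rho$ and $\alpha<\beta<2\alpha$. Part (i) proves it, with
$\beta=(1+\gamma)\alpha$.
\item By (ii), the ratio $E_z(\Ge)/\Ge^{\gamma(z)}$ has no limit, whichever
rectifiable curve, Szeg\H{o} measure and point $z\in\Omega$ are chosen.
\item For $\Gamma=[-1,1]+ih$, an upper bound $\theta(z)$ for the exponent is
given in \cite{GH} in terms of elliptic functions. By \eqref{eq:gammaPsi} it
equals the exponent for every $h>0$.
\item For disconnected or nonrectifiable $\Gamma$ we claim only the two-sided
estimates of Theorem~\ref{thm:power} and Corollary~\ref{cor:balance}.
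\end{enumerate}
\end{remark}

\subsection{Chebyshev polynomials}

A monic polynomial of degree $n$ has maximum modulus at least $(\capa K)^n$ on
a compact set $K$, where $\capa$ is logarithmic capacity. The least possible
ratio of these two quantities is the $n$th \emph{Widom factor} of $K$.

\begin{theorem}[Widom factors]\label{thm:widom}
There is an absolute constant $C$ such that, for every continuum $K\subset\CC$
and every $n\ge1$, some monic polynomial $P$ of degree $n$ satisfies
$\max_K|P|\le C(\capa K)^n$.
\end{theorem}

This is the simplest application of our construction, and it comes at the end
of the next section.

\section{A priori estimates on a level curve}\label{sec:apriori}

\noindent\textbf{Notation:} All constants in this section are absolute. Let $K$
be a continuum with connected complement. Let
$\psi(w)=(\capa K)w+O(1)$ map $\{|w|>1\}$ conformally onto $\CC\setminus K$,
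and let $\Phi=\psi^{-1}$. The Green function $G=\ln|\Phi|$, extended by zero
to $K$, is continuous and subharmonic in $\CC$. Its Riesz measure is the
equilibrium measure $\nu$, a probability measure on $K$. Put
$\chi(\xi)=\psi(e^\xi)$ for $\Re\xi>0$. For a fixed integer $n\ge1$ write
\[
w_\theta=e^{\frac1n+i\theta},\qquad\zeta_\theta=\psi(w_\theta),\qquad
d_\theta=\frac1n\Big|\chi'\Big(\frac1n+i\theta\Big)\Big|,\qquad
k(\theta,a)=\frac{d_\theta}{|\zeta_\theta-a|}.
\]
Thus $\zeta_\theta$ traces the level curve $\Lambda_n=\{G=1/n\}$, and
$|d\zeta_\theta|=nd_\theta\,d\theta$. Integrals in $\theta$ are over one period.

\subsection{Distortion and growth}

\begin{lemma}\label{lem:koebe}
For all $a\in K$, $\theta,y\in\RR$ and $T>0$,
\begin{gather}
k(\theta,a)\le4,\qquad|\zeta_\theta-a|\le6\diam K,\label{eq:k4}\\
|\zeta_{\theta+y/n}-\zeta_\theta|\le C(1+|y|)^9d_\theta,\label{eq:dist}\\
n\int_{\{T/2<|\zeta_\theta-a|\le T\}}k(\theta,a)^2\,d\theta\le C.\label{eq:area}
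\end{gather}
\end{lemma}

\begin{proof}
If $0<\Re\xi\le\pi$, then $\chi$ is univalent in $B(\xi,\Re\xi)$ and omits $K$.
Koebe's one-quarter theorem gives $k\le4$. The growth theorem, applied to the
univalent function $\capa K/(\psi(1/x)-a)$ in $|x|<1$, gives
$|\psi(w)-a|\le(\capa K)(1+|w|)^2/|w|$. Since $|w_\theta|\le e$ and
$\capa K\le\diam K$, this proves \eqref{eq:k4}.

The estimate of the second coefficient of a univalent function gives
\begin{equation}\label{eq:a2}
|\chi''(\xi)/\chi'(\xi)|\le4/\Re\xi,\qquad0<\Re\xi\le\pi.
\end{equation}
For $|t|\le\pi$ join $\frac1n+i\theta$ to $\frac1n+i(\theta+t)$ by two
horizontal segments and a vertical one on the line
$\Re\xi=\max(\frac1n,|t|)$. Integrating \eqref{eq:a2} we get
$d_{\theta+t}\le e^4(1+n|t|)^8d_\theta$. By periodicity this holds for all real
$t$, and integration in $t$ gives \eqref{eq:dist}.

Finally, consider the points $\chi(s+i\theta)$ with $1/n\le s\le2/n$ and
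$|\zeta_\theta-a|\le T$. For these parameters $d_\theta\le4T$, and
$|\chi'(s+i\theta)|$ lies between $nd_\theta/16$ and $16nd_\theta$ by
\eqref{eq:a2}. So the points lie within distance $65T$ of $a$, and they fill an
area of at least $16^{-2}n\int_{\{|\zeta_\theta-a|\le T\}}d_\theta^2\,d\theta$.
This proves \eqref{eq:area}.
\end{proof}

Estimate \eqref{eq:area} controls one dyadic scale around $a$, but the number
of scales grows with $n$. To sum over them we use the fact that the equilibrium
measure of a disk centered at $a$ is at least a geometrically growing multiple
of $1/n$, once the disk reaches $\Lambda_n$.

\begin{lemma}\label{lem:growth}
Let $a\in K$ and $t_a=\dist(a,\Lambda_n)$. Then
\[
n\,\nu(B(a,2T))\ge c\,(T/t_a)^{1/2},\qquad t_a\le T\le6\diam K.
\]
\end{lemma}

\begin{proof}
Let $G^*(t)$ and $I(t)$ be the maximum and the mean of $G$ on the circle
$|x-a|=t$. Both are nondecreasing. If $T\le\frac12\diam K$, then $K$ joins $a$
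to the circle $|x-a|=T$. By Beurling's projection theorem
\cite[Ch.~III]{GM}, the harmonic measure of this circle in $B(a,T)\setminus K$,
at a point $x$, is at most $C(|x-a|/T)^{1/2}$. As $G=0$ on $K$,
\begin{equation}\label{eq:beurling}
G^*(t)\le C(t/T)^{1/2}G^*(T),\qquad0<t\le T.
\end{equation}
By monotonicity of $G^*$ this remains true for $T\le6\diam K$, with a larger
$C$. Choose an absolute $\delta\in(0,1)$ such that
$G^*(\delta T)\le G^*(T)/6$. Since $G\ge0$, its Poisson majorant in $B(a,2T)$
gives $G^*(T)\le3I(2T)$. Hence, by Jensen's formula,
\[
\frac{G^*(T)}6\le I(2T)-I(\delta T)
=\int_{\delta T}^{2T}\nu(B(a,t))\frac{dt}t\le\nu(B(a,2T))\ln\frac2\delta.
\]
It remains to apply \eqref{eq:beurling} with $t=t_a$, where $G^*(t_a)\ge1/n$.
\end{proof}

\subsection{The weight}

\begin{lemma}\label{lem:weight}
There is a continuous $2\pi$-periodic function $V=V_n\ge1$ such that
\begin{equation}\label{eq:weight}
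\sup_{a\in K}\ n\int\frac{k(\theta,a)^4}{V(\theta)}\,d\theta\le C,
\qquad\int V\,dm\le C.
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
V_0(\theta)=\Big(n\int_Kk(\theta,x)^4\,d\nu(x)\Big)^{1/2}.
\]
Fix $a\in K$ and $\theta$, and let $T=|\zeta_\theta-a|$. For $x\in K\cap B(a,2T)$ we
have $k(\theta,x)\ge k(\theta,a)/3$. Therefore Lemma~\ref{lem:growth} gives
\[
V_0(\theta)\ge c\,k(\theta,a)^2\big(|\zeta_\theta-a|/t_a\big)^{1/4}.
\]
Split the period into the sets $\{2^{j-1}t_a<|\zeta_\theta-a|\le2^jt_a\}$,
$j\ge0$, and use \eqref{eq:area} on each of them:
\[
n\int\frac{k(\theta,a)^4}{V_0(\theta)}\,d\theta
\le C\sum_{j\ge0}2^{-j/4}\le C'.
\]
Now integrate this inequality with respect to $d\nu(a)$. By Fubini's theorem
and the definition of $V_0$, the left-hand side becomes $\int V_0\,d\theta$.
So $V=\max(1,V_0)$ has both properties.
\end{proof}

\subsection{The localized Cauchy integral}

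The next lemma is a version of Dzyadyk's kernel estimate \cite{ABD}. We include
the proof because formula \eqref{eq:R} is needed later. Fix a Schwartz function
$J$ on $\RR$ whose transform $\hat J(s)=\int J(y)e^{-isy}dy$ is supported in
$[-\frac18,\frac18]$ and satisfies $\hat J(0)=1$.

\begin{lemma}\label{lem:kernel}
There are polynomials $R_\theta$ of degree at most $n/8$, depending
continuously on $\theta$, such that $R_\theta(\zeta_\theta)=1$ and, for $a\in K$,
\begin{equation}\label{eq:R}
R_\theta(a)=\int_\RR J(y)\,
\frac{\zeta_{\theta+y/n}-\zeta_\theta}{\zeta_{\theta+y/n}-a}\,dy,
\qquad|R_\theta(a)|\le Ck(\theta,a).
\end{equation}
\end{lemma}

\begin{proof}
For $a\in K$ and $|w|>1$ we have $1/(\psi(w)-a)=\sum_{j\ge1}Q_j(a)w^{-j}$.
Expansion in powers of $a/\psi(w)$ near infinity shows that $Q_j$ is a
polynomial of degree $j-1$. Put
\[
R_\theta(a)=1-(\zeta_\theta-a)\sum_{1\le j\le n/8}\hat J(j/n)\,Q_j(a)\,w_\theta^{-j}.
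\]
For $a\in K$ the sum equals $\int J(y)(\zeta_{\theta+y/n}-a)^{-1}dy$, which
gives the formula in \eqref{eq:R}. Applying \eqref{eq:dist} and \eqref{eq:k4}
at the point $\theta+y/n$, we get
$|\zeta_\theta-a|\le C(1+|y|)^9|\zeta_{\theta+y/n}-a|$. A second use of
\eqref{eq:dist} yields
\begin{equation}\label{eq:dom}
\Big|\frac{\zeta_{\theta+y/n}-\zeta_\theta}{\zeta_{\theta+y/n}-a}\Big|
\le C(1+|y|)^{18}k(\theta,a),
\end{equation}
and the bound follows.
\end{proof}

For $F\in L^\infty(\Lambda_n)$ and $a\notin\Lambda_n$ define
\[
(\CT_nF)(a)=\frac1{2\pi i}\int_{\Lambda_n}
\frac{F(\zeta_\theta)R_\theta(a)^4}{\zeta_\theta-a}\,d\zeta_\theta.
\]
Since $R_\theta(\zeta_\theta)=1$, this differs from the Cauchy integral of $F$
by a polynomial of degree less than $n/2$. Cauchy's theorem then has two
consequences.
\begin{itemize}
\item[(T1)] If $F$ is bounded and analytic in a ring whose inner boundary is
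$\Lambda_n$, then $\CT_nF$ continues analytically from the interior of
$\Lambda_n$ into the ring, and the continuation equals $F+\CT_nF$.
\item[(T2)] If $F(\psi(w))=w^ng(w)$, with $g$ bounded and analytic in
$|w|>e^{1/n}$, then in the interior of $\Lambda_n$ the function $\CT_nF$ is a
polynomial $g(\infty)(\capa K)^{-n}a^n+\dots$ of degree at most $n$.
\end{itemize}
On $K$, estimates \eqref{eq:R} and \eqref{eq:weight} give
\begin{equation}\label{eq:onK}
|\CT_nF(a)|\le Cn\int|F(\zeta_\theta)|\,k(\theta,a)^5d\theta
\le C\mathop{\rm ess\,sup}_\theta\ |F(\zeta_\theta)|\,V(\theta)\,k(\theta,a).
\end{equation}
Off $K$ we use the Bernstein--Walsh inequality
$|P|\le e^{G\deg P}\max_K|P|$ for $P=R_\theta$. The length of $\Lambda_n$ is at
most $Cn\diam K$ by \eqref{eq:k4}, so
\begin{equation}\label{eq:offK}
|\CT_nF(a)|\le\frac{Cn\diam K}{\dist(a,\Lambda_n)}\,e^{nG(a)/2}\,\|F\|_{L^\infty(\Lambda_n)}.
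\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:widom}]
Filling in the bounded components of $\CC\setminus K$ does not change the
capacity, so we may assume that $\CC\setminus K$ is connected. Let $g$ be the
outer function in $\{|w|>e^{1/n}\}\cup\{\infty\}$ with
$|g(w_\theta)|=1/V(\theta)$ and $g(\infty)>0$. Then $|g|\le1$, and by Jensen's
inequality and \eqref{eq:weight},
\begin{equation}\label{eq:ginf}
g(\infty)=\exp\Big(-\int\ln V\,dm\Big)\ge\Big(\int V\,dm\Big)^{-1}\ge c.
\end{equation}
By \eqref{eq:onK} and \eqref{eq:k4}, the polynomial in (T2) is bounded on $K$
by an absolute constant. Divide it by its leading coefficient.
\end{proof}

\section{Proof of the power law transition principle}\label{sec:power}

\subsection{The upper bound}

Let $f\in H^2$ be bounded and continuous up to $\RR$. Then
$\ln|f(z)|^2\le\int\ln|f|^2d\omega_z$. On $\RR$ the measure $\omega_z$ is
dominated by the harmonic measure of $\HH$, and hence by $dx/(\pi\Im z)$.
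Assume $S_\mu(z)>0$. Jensen's inequality gives
\[
\int_\Gamma\ln(|f|^2v)\,d\omega_z\le\gamma\ln\frac{\|f\|_\mu^2}{\gamma},\qquad
\int_\RR\ln|f|^2d\omega_z\le(1-\gamma)\ln\frac{\|f\|_{H^2}^2}{(1-\gamma)\pi\Im z}.
\]
Since $\gamma^{-\gamma}(1-\gamma)^{\gamma-1}\le2$, we obtain
\[
|f(z)|^2\le\frac{2(\pi\Im z)^{\gamma-1}}{S_\mu(z)^2}\,
\|f\|_\mu^{2\gamma}\,\|f\|_{H^2}^{2-2\gamma}.
\]
For general $f\in H^2$ apply this to $f(\cdot+ih)$ and let $h\downarrow0$. This
proves the last inequality in \eqref{eq:power}.

\subsection{The lower bound}

For $\phi=1$ the following lemma says that the two-constants theorem is sharp
within a constant factor.

\begin{lemma}\label{lem:test}
There is $C=C(\Gamma,z)$ with the following property. For every continuous
$\phi>0$ on $\Gamma$ and every real $N\ge N_0(\Gamma,z,\phi)$ there is a
function $f$, analytic in $\HH$, such that
\[
|f|\le Ce^N\text{ in }\HH,\qquad|f|\le C\phi\text{ on }\Gamma,\qquad
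|f(z)|\ge\frac{e^{N(1-\gamma(z))}}C\exp\int_\Gamma\ln\phi\,d\omega_z.
\]
\end{lemma}

\begin{proof}
The statement is conformally invariant, so we replace $\HH$ by the unit disk
$\DD$. Constants $C,c,L,L'$ depend only on $\Gamma$ and $z$, while the symbols
$O$ and $o$ may also depend on $\phi$.

The set $\DD\setminus\Omega$ is a finite union of disjoint continua $K_j$ with
connected complements. An index $j$ marks the objects of
Section~\ref{sec:apriori} associated with $K_j$. Choose $t_0>0$ so small that
the closed Jordan domains $K_j'=\{G_j\le t_0\}$ are disjoint and lie in
$\DD\setminus\{z\}$. The function $\gamma(\cdot)$ is harmonic in $\Omega$, with
boundary values $1$ on each $\partial K_j$ and $0$ on $\partial\DD$. By the
maximum principle,
\begin{equation}\label{eq:compare}
1-\gamma\le G_j/t_0\qquad\text{in }K_j'\setminus K_j.
\end{equation}

Let $L=\max_j\max_{\overline\DD}G_j$. A function analytic near $\bigcup K_j'$
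can be approximated there by polynomials with an error that decays
geometrically in the degree \cite[Ch.~IV]{Wa}. So for large $n$ there are
polynomials $s_j$ of degree at most $Cn$ with $|s_j-1|\le e^{-Ln}$ on $K_j'$
and $|s_j|\le e^{-Ln}$ on $K_i'$ for $i\ne j$. By the Bernstein--Walsh
inequality, $|s_j|\le e^{L'n}$ in $\DD$ for some $L'>0$. We take
\[
n=\Big\lfloor\frac{N(1-\gamma(z))}{2(L+L')}\Big\rfloor.
\]

Extend $\ln\phi$ to a continuous function $h$ on $\overline\DD$ that is
harmonic in $\Omega$ and vanishes on $\partial\DD$. The conjugate of $G_j$ has
period $2\pi$ around $K_j$ and no period around the other $K_i$. Hence there
are $\beta_j\in[0,1)$ and an analytic function $F_0$ in $\Omega$ with
\[
\ln|F_0|=N(1-\gamma)+h+\sum_j\beta_jG_j.
\]
Let $g_j$ be the outer function used for $K_j$ in the proof of
Theorem~\ref{thm:widom}. In the part of $\DD$ outside all the curves
$\Lambda_{n,j}$ put $F=F_0\prod_jg_j\circ\Phi_j$. By \eqref{eq:ginf} and
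Harnack's inequality outside $K_j'$, we have $|g_j(\Phi_j(z))|\ge c$. Using
also \eqref{eq:compare} and $N/n\le C$, we find
\begin{equation}\label{eq:F}
|F(z)|\ge c\,e^{N(1-\gamma(z))+h(z)},\quad
\limsup_{|\zeta|\to1}|F(\zeta)|\le Ce^N,\quad
|F|\le\frac{Ce^h}{V_j}\text{ on }\Lambda_{n,j}.
\end{equation}
Define
\[
f=F+\sum_jf_j,\qquad f_j=s_j\,\CT_{n,j}(F/s_j),
\]
where the term $F$ is omitted inside the curves $\Lambda_{n,j}$. By (T1), $f$
extends analytically across these curves, and so is analytic in $\DD$.

By \eqref{eq:offK}, $\CT_{n,j}(F/s_j)=O(ne^{Ln/2})$ in $\DD\setminus K_j'$.
Thus $f_j=o(1)$ on $K_i$ for $i\ne j$, and $f_j=O(e^{N(1-\gamma(z))/2})$ at $z$
and near $\partial\DD$. Since $h(z)=\int_\Gamma\ln\phi\,d\omega_z$, the first
and third assertions follow from \eqref{eq:F} and the maximum principle.

For $a\in K_j$, estimates \eqref{eq:onK} and \eqref{eq:F} give
$|f_j(a)|\le C\sup_\theta e^{h(\zeta_\theta)}k(\theta,a)$. Choose $\delta>0$ so
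that $e^{h(\zeta)}\le2e^{h(a)}$ whenever $|\zeta-a|\le\delta$. The values of
$\theta$ with $|\zeta_\theta-a|\le\delta$ contribute at most $8e^{h(a)}$ to
the supremum. For the other values,
$k(\theta,a)\le4\dist(\zeta_\theta,K_j)/\delta=o(1)$ uniformly. This proves the
second assertion.
\end{proof}

Given $\phi$ and a small $\Ge$, define $N$ by $\Ge=e^{-N}\|\phi\|_\mu$. The
function $f(\zeta)/(C\sqrt\pi\,e^N(\zeta+i))$ is admissible for $E_z(\Ge)$, so
\[
\liminf_{\Ge\to0}\frac{E_z(\Ge)}{\Ge^\gamma}
\ge c(\Gamma,z)\,\|\phi\|_\mu^{-\gamma}\exp\int_\Gamma\ln\phi\,d\omega_z.
\]
This inequality extends to Borel functions $\phi$ that are bounded above and
away from zero, since they are $(\mu+\omega_z)$-a.e.\ limits of continuous
functions with the same bounds. For $t>0$ take $\phi^2=t$ on an
$\omega_z$-null set carrying $\mu_s$, and $\phi^2=t+(v+t)^{-1}$ elsewhere. Then
$\|\phi\|_\mu^2\le t\mu(\Gamma)+\gamma\le1$ for small $t$, and
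$\ln\phi\ge-\frac12\ln(v+t)$ holds $\omega_z$-a.e. Letting $t\downarrow0$ and
using monotone convergence, we get the first inequality in \eqref{eq:power}.
This completes the proof of Theorem~\ref{thm:power}.

\subsection{The integral equation}

Let $\mu$ be a Szeg\H{o} measure. For $\eta>0$ put
\begin{equation}\label{eq:q}
q(\eta)=\sum_{n\ge1}\frac{|\varphi_n(z)|^2}{\lambda_n+\eta}
=\max_{f\ne0}\frac{|f(z)|^2}{\|f\|_\mu^2+\eta\|f\|_{H^2}^2}.
\end{equation}
The second equality is the Cauchy--Schwarz inequality, and the maximum is
attained at $u=(\CK+\eta)^{-1}p_z$. Expanding $u$ in the basis $\varphi_n$
gives
\begin{equation}\label{eq:unorms}
u(z)=2\pi q,\qquad\|u\|_{H^2}^2=-4\pi^2q',\qquad\|u\|_\mu^2=4\pi^2(\eta q)'.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:balance}]
By \eqref{eq:q}, $\Ge^2q(\Ge^2)\le E_z(\Ge)^2\le2\Ge^2q(\Ge^2)$. So
Theorem~\ref{thm:power} gives $q(\eta)\simeq\eta^{\gamma-1}$ as $\eta\to0$. The
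positive quantities $-\eta q'$ and $(\eta q)'$ add up to $q$, so both are
$\lesssim\eta^{\gamma-1}$. The series shows that $q$ is convex and $\eta q$ is
concave. Hence, for $A>1$,
\[
-\eta q'(\eta)\ge\frac{q(\eta)-q(A\eta)}{A-1},\qquad
(\eta q)'(\eta)\ge\frac{Aq(A\eta)-q(\eta)}{A-1}.
\]
Since $0<\gamma<1$, both right-hand sides are at least a positive multiple of
$\eta^{\gamma-1}$ for a large fixed $A$ and all small $\eta$. Now use
\eqref{eq:unorms} with $\eta=\Ge^2$.
\end{proof}

We also record the exact form of the duality used in \cite[Section~5]{GH}.

\begin{lemma}\label{lem:dual}
For all small $\Ge$ we have $E_z(\Ge)^2=\min_{\eta>0}(\Ge^2+\eta)q(\eta)$.
\end{lemma}

\begin{proof}
By \eqref{eq:q}, $E_z(\Ge)^2\le(\Ge^2+\eta)q(\eta)$ for every $\eta$. The
right-hand side tends to $\infty$ as $\eta\to0$, tends to
$\sum|\varphi_n(z)|^2>0$ as $\eta\to\infty$, and is $O(\Ge^{2\gamma})$ at
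$\eta=\Ge^2$. For small $\Ge$ it therefore has a minimum, at which
$(\eta q)'=-\Ge^2q'$. By \eqref{eq:unorms} this says
$\|u\|_\mu=\Ge\|u\|_{H^2}$. So $u/\|u\|_{H^2}$ is admissible and gives equality.
\end{proof}

\section{Orthogonal polynomials on a rectifiable continuum}\label{sec:op}

\noindent\textbf{Notation:} We keep the notation of Section~\ref{sec:apriori}
and assume in addition that $\partial K$ has finite length. Then $\psi'$
belongs to the Hardy class $H^1$ of the exterior of the unit disk, $\psi$ is
continuous up to the circle, and $\tau(\theta)=\psi(e^{i\theta})$ is absolutely
continuous; see \cite[Ch.~10]{P75} and \cite[Ch.~3]{Du}. The measure $\nu$ is
the image of $m$ under $\tau$. We regard $\theta$ as a point of $\RR/2\pi\ZZ$.

\subsection{The two sides of the boundary}

For $\theta$ in a Borel set $X_0$ of full measure, $\chi'$ has a finite
nontangential limit $b(\theta)\ne0$ at $i\theta$. Moreover
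$\ln|b|\in L^1(m)$ and $\tau'=ib$ a.e. For $\theta\in X_0$ we have
$\chi(i\theta+\xi)=\tau(\theta)+b(\theta)\xi+o(\xi)$ as $\xi\to0$
nontangentially. By Rouch\'e's theorem, the image of any neighborhood of
$i\theta$ contains an initial segment of each ray from $\tau(\theta)$ that
makes an acute angle with $b(\theta)$. As $\psi$ is univalent,
\begin{equation}\label{eq:opposite}
\theta\ne\theta'\text{ in }X_0,\quad\tau(\theta)=\tau(\theta')
\qquad\Longrightarrow\qquad b(\theta)/b(\theta')<0.
\end{equation}
In particular, $\tau$ is at most two-to-one on $X_0$.

Call a compact set $X\subset X_0$ \emph{good} if
$\chi'(i\theta+\xi)\to b(\theta)$ uniformly in $\theta\in X$ as $\xi\to0$ with
$|\arg\xi|\le\pi/4$. By Egorov's theorem there are good sets with $m(X)$
arbitrarily close to $1$. On a good set $b$ is continuous. Integrating $\chi'$
along the legs of the right isosceles triangle with hypotenuse
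$[i\theta,i\theta']$ gives
\begin{equation}\label{eq:diff}
\tau(\theta')-\tau(\theta)=i\big(b(\theta)+o(1)\big)(\theta'-\theta),
\end{equation}
uniformly for $\theta,\theta'\in X$ as $\theta'-\theta\to0$.

For a Borel function $h$ on the circle define
\[
(\Sigma h)(a)=\sum_{\theta\in X_0:\ \tau(\theta)=a}h(\theta),\qquad a\in K.
\]
This is a Borel function, because $X_0$ splits into two Borel sets on which
$\tau$ is injective. Let $\mu$ be a finite positive measure on $K$. Then
$Y\mapsto\int\Sigma\one_Y\,d\mu$ is a finite measure on the circle. Let $W\,dm$
be its absolutely continuous part, and remove from $X_0$ a null set carrying
its singular part. After this,
\begin{equation}\label{eq:lift}
\int\Sigma h\,d\mu=\int hW\,dm,\qquad\|\Sigma h\|_\mu\le\sqrt2\,\|h\|_W,
\end{equation}
where $\|\cdot\|_W$ is the norm of $L^2(W\,dm)$. If $v_0$ is the density of the
absolutely continuous part of $\mu$ with respect to $\nu$, then for compact
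$Y\subset X_0$
\[
\int_YW\,dm\ge\mu(\tau(Y))\ge\int_{\tau(Y)}v_0\,d\nu\ge\int_Yv_0\circ\tau\,dm.
\]
So $W\ge v_0\circ\tau$ a.e., and
\begin{equation}\label{eq:szego}
\int\ln v_0\,d\nu>-\infty\qquad\Longrightarrow\qquad\ln W\in L^1(m).
\end{equation}

The next lemma collects classical facts about arc length. Part (b) is a form of
Zinsmeister's theorem \cite{Zi} that Ahlfors regular domains are Smirnov
domains.

\begin{lemma}\label{lem:length}\mbox{}
\begin{itemize}
\item[(a)] Arc length on a finite union $\Gamma\subset\HH$ of continua of
finite length is a Szeg\H{o} measure.
\item[(b)] If $\partial K$ is Ahlfors regular, then $\psi'$ is an outer function.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The change of variables formula for the absolutely continuous curve $\tau$
reads
\begin{equation}\label{eq:change}
\int_{\partial K}\Sigma h\,ds=\int h\,|b|\,d\theta.
\end{equation}
Hence $d\nu/ds=\Sigma(1/(2\pi|b|))$. This sum has at most two terms and
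$x\ln^+x$ is convex, so
\[
\int\ln^+\frac{d\nu}{ds}\,d\nu\le\int\ln^+\frac1{\pi|b|}\,dm<\infty.
\]
Apply this to each component $K$ of $\HH\setminus\Omega$; its boundary lies in
$\Gamma$. On $K$ we have $\omega_z\le C\nu$, by monotonicity of harmonic measure
in the domain and Harnack's inequality. Thus
$\int_\Gamma\ln^+(d\omega_z/ds)\,d\omega_z<\infty$. This is the claim, since
$v=(d\omega_z/ds)^{-1}$ holds $\omega_z$-a.e.

(b) Let $I$ be the inner factor of $\psi'$; it has no zeros. For $1<|w|<2$ the
function
\[
h(x)=\psi'(x)\Big(\frac{x-w}{\psi(x)-\psi(w)}\Big)^2
\]
is in $H^1$ and has the same inner factor, because the second factor is bounded
above and away from zero. Estimate $h/I$ at $w$ by its Poisson integral, and
use \eqref{eq:change}, Ahlfors regularity and Koebe's theorem:
\[
\frac1{|\psi'(w)I(w)|}\le\frac{|w|^2-1}{\pi}\int_{\partial K}\frac{ds(a)}{|a-\psi(w)|^2}
\le\frac{C(|w|-1)}{\dist(\psi(w),K)}\le\frac{4C}{|\psi'(w)|}.
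\]
So $1/I$ is bounded, and $I$ is constant.
\end{proof}

The contributions of the two sides become orthogonal at high frequencies. For
smooth arcs this is due to Widom \cite[Lemma~12.1]{W69}.

\begin{lemma}\label{lem:RL}
If $h\in L^2(W\,dm)$, then $\|\Sigma(e^{in\theta}h)\|_\mu\to\|h\|_W$ as
$n\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:lift} we may assume that $h$ vanishes off a good set $X$. The pairs
$(\theta,\theta')\in X^2$ with $\tau(\theta)=\tau(\theta')$ and
$b(\theta)/b(\theta')<0$ form a compact set. By \eqref{eq:opposite} it is the
graph of a continuous involution $\iota$ of a compact set $Y\subset X$, and
\[
\|\Sigma(e^{in\theta}h)\|_\mu^2=\|h\|_W^2
+\int_Ye^{in(\theta-\iota\theta)}h(\theta)\overline{h(\iota\theta)}\,W\,dm.
\]
For nearby $\theta,\theta'\in Y$, formula \eqref{eq:diff} gives
$\iota\theta'-\iota\theta=(b(\theta)/b(\iota\theta)+o(1))(\theta'-\theta)$, and
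the coefficient is negative. So the map $\theta\mapsto\theta-\iota\theta$
locally does not decrease distances on $Y$, and the preimage of a null set is
null. The last integral is therefore a Fourier coefficient of a finite
absolutely continuous measure, and it tends to zero.
\end{proof}

\subsection{Asymptotics of the polynomials}

\begin{theorem}\label{thm:op}
Let $\partial K$ have finite length and let $\mu$ be a finite positive measure
on $K$ with $\ln W\in L^1(m)$. Let $D$ be the outer function in
$\{|w|>1\}\cup\{\infty\}$ with $|D|^2=W$ on the circle and $D(\infty)>0$. Let
$P_n$ be the orthonormal polynomials of $\mu$, with positive leading
coefficients. Then
\[
H_n(w):=w^{-n}P_n(\psi(w))\longrightarrow1/D(w)
\]
uniformly in $|w|\ge r$, for every $r>1$.
\end{theorem}

\begin{proof}
The main task is to show that
\begin{equation}\label{eq:lead}
\limsup_{n\to\infty}1/H_n(\infty)\le D(\infty).
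\end{equation}
The number $1/H_n(\infty)$ is the least $L^2(\mu)$ norm of a polynomial
$(\capa K)^{-n}a^n+\dots$ of degree $n$. By Szeg\H{o}'s theorem on the circle,
$D(\infty)$ is the infimum of $\|H\|_W$ over polynomials $H$ in $1/w$ with
$H(\infty)=1$. Fix such an $H$.

\medskip\noindent\emph{Step 1: trial polynomials.}
Let $A>1$, and let $X$ be a good set with $m(X)\ge1-1/A$. Let $g_n$ be the outer
function in $\{|w|>e^{1/n}\}\cup\{\infty\}$ with $g_n(\infty)>0$ and
\[
|g_n(w_\theta)|=\begin{cases}\min(1,A/V_n(\theta)),&\theta\in X,\\
1/(AV_n(\theta)),&\theta\notin X.\end{cases}
\]
We abbreviate $g_n(w_\theta)$ to $g_n(\theta)$. We have $|g_n|\le1$ and
$-\ln|g_n|\le V_n/A+2(1-\one_X)\ln A$. Hence, by \eqref{eq:weight},
\begin{equation}\label{eq:gn}
-\ln g_n(\infty)\le\frac{C+2\ln A}A,\qquad\int|g_n-1|^2dm\le2-2g_n(\infty).
\end{equation}
Let $\tilde P_n$ be the polynomial given by (T2) with $g=g_nH$. Its leading
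coefficient is $g_n(\infty)(\capa K)^{-n}$. For $a\in K$,
\[
\tilde P_n(a)=\int g_n(\theta)L_n(\theta,a)\,d\theta,\qquad
L_n(\theta,a)=\frac{w_\theta^nH(w_\theta)R_\theta(a)^4\,\chi'(\frac1n+i\theta)}
{2\pi(\zeta_\theta-a)},
\]
and $|L_n|\le C_Hnk^5$, where $C_H$ depends only on $H$. By \eqref{eq:weight},
the complement of $X$ contributes at most $C_H/A$ to this integral, while for
Borel $Y\subset X$
\begin{equation}\label{eq:tail}
\int_Y|g_n(\theta)L_n(\theta,a)|\,d\theta\le C_HA\sup_{\theta\in Y}k(\theta,a).
\end{equation}

\medskip\noindent\emph{Step 2: localization.}
Fix $a\in K$. Let $\theta_j$ be the points of $X$ with $\tau(\theta_j)=a$; there
are at most two. On $X$, both $d_\theta$ and $|\zeta_\theta-\tau(\theta)|$ are
$O(1/n)$ uniformly. By \eqref{eq:diff} and compactness,
$|\tau(\theta)-a|\ge c\min_j|\theta-\theta_j|$ on $X$ for some $c=c(a,X)>0$. (If
there is no $\theta_j$, then $|\tau(\theta)-a|\ge c$.) So by \eqref{eq:tail}
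the part of $X$ outside the intervals $|\theta-\theta_j|\le T/n$ contributes an
amount that tends to zero when first $n\to\infty$ and then $T\to\infty$.

Inside such an interval put $\theta=\theta_j+x/n$ and $\xi=1+ix$. For each real
$x$ we have $n(\zeta_\theta-a)\to b(\theta_j)\xi$ and
$\chi'(\frac1n+i\theta)\to b(\theta_j)$. By \eqref{eq:R}, \eqref{eq:dom} and
dominated convergence,
\[
R_\theta(a)\to R_*(\xi):=\int_\RR\frac{iy\,J(y)}{\xi+iy}\,dy
=1-\xi\int_0^\infty\hat J(s)e^{-s\xi}ds=-\int_0^{1/8}\hat J'(s)e^{-s\xi}ds.
\]
Consequently, pointwise and boundedly in $x$,
\[
\frac{e^{-in\theta_j}}nL_n\Big(\theta_j+\frac xn,a\Big)\to H(e^{i\theta_j})\,\ell(x),
\qquad\ell(x)=\frac{e^\xi R_*(\xi)^4}{2\pi\xi}.
\]
An integration by parts shows that $R_*(1+ix)=O(1/|x|)$, so $\ell\in L^1(\RR)$.
The last formula for $R_*$ defines an entire function with $R_*(0)=1$ and
$|e^\xi R_*(\xi)^4|\le Ce^{\Re\xi/2}$ for $\Re\xi\le1$. Closing the contour to
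the left and using Jordan's lemma, we get $\int_\RR\ell\,dx=1$.

Put $\tilde g_n(\theta)=\one_X(\theta)\int_\RR(\one_Xg_n)(\theta+x/n)\,\ell(x)\,dx$.
We have shown that, for every $a\in K$,
\[
\int_Xg_n(\theta)L_n(\theta,a)\,d\theta
-\Sigma\big(e^{in\theta}H(e^{i\theta})\tilde g_n\big)(a)\longrightarrow0.
\]
By \eqref{eq:tail} this difference is bounded uniformly in $a$ and $n$, so it
tends to zero in $L^2(\mu)$.

\medskip\noindent\emph{Step 3: proof of \eqref{eq:lead}.}
Steps 1 and 2, Lemma~\ref{lem:RL} and \eqref{eq:lift} give
\[
\limsup_{n\to\infty}\|\tilde P_n\|_\mu
\le\|H\|_W+C_H\sup_n\|\tilde g_n-1\|_W+C_H\mu(K)^{1/2}/A.
\]
Now let $A\to\infty$. By \eqref{eq:gn}, $g_n(\infty)\to1$ and $\one_Xg_n\to1$ in
$L^2(m)$, uniformly in $n$. Since $\int\ell\,dx=1$, also $\tilde g_n\to1$ in
$L^2(m)$ uniformly in $n$. As $|\tilde g_n|\le\|\ell\|_{L^1}$ and
$W\in L^1(m)$, it follows that $\sup_n\|\tilde g_n-1\|_W\to0$. Thus
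$\limsup1/H_n(\infty)\le\|H\|_W$, and \eqref{eq:lead} follows.

\medskip\noindent\emph{Step 4: convergence.}
By \eqref{eq:lift}, $(H_n,h)_W=(P_n,\Sigma(e^{in\theta}h))_\mu$ for every
$h\in L^2(W\,dm)$. Hence $\|H_n\|_W\le\sqrt2$, and Lemma~\ref{lem:RL} gives
$\limsup|(H_n,h)_W|\le\|h\|_W$. So the functions $DH_n$ are bounded in the
Hardy space of the exterior of the unit disk, normed by $L^2(m)$, and each weak
limit point has norm at most $1$. By \eqref{eq:lead} its value at infinity is at
least $1$, so it is the constant $1$. Thus $DH_n\to1$ weakly, and hence uniformly
in $|w|\ge r$.
\end{proof}

\section{Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

\subsection{Reduction to a level curve}

Put $r=\sqrt\rho$. We use the classical device of conformal welding to turn
$\RR$ into a level curve of a Green function. The map $\Psi$ extends
conformally across $\RR\cup\{\infty\}$ by reflection. Glue $\HH$ to
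$\{|w|>1\}\cup\{\infty\}$ by identifying $\zeta\in\Omega$ with
$w=r\Psi(\zeta)$. The result is a compact Riemann surface homeomorphic to the
sphere. Uniformize it so that $w=\infty$ goes to $\infty$. After a rotation, we
obtain a conformal map $\Xi$ of $\HH$ onto a bounded domain $U$, such that the
exterior map $\psi$ of $K=\Xi(\HH\setminus\Omega)$ satisfies
\begin{equation}\label{eq:weld}
\Xi=\psi(r\Psi)\text{ in }\Omega,\qquad\partial U=\psi(\{|w|=r\}).
\end{equation}

Let $\CH(U)$ be the Smirnov space of $U$. Since $\partial U$ is an analytic
curve, it is the closure of the polynomials in $L^2(\partial U,ds)$. The map
$f\mapsto(f\circ\Xi)\sqrt{\Xi'}$ is unitary from $\CH(U)$ onto $H^2$
\cite[Chs.~10, 11]{Du}. It replaces $\mu$ by the image of $|\Xi'|\mu$ under
$\Xi$, which we again call $\mu$. In particular, arc length goes to arc length.
As $\Xi$ is bi-Lipschitz on compact subsets of $\HH$, finite length and Ahlfors
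regularity are preserved.

The harmonic measure of the annulus $1<|w|<r$ at a fixed point has a positive
continuous density on the unit circle. So the image of $\omega_z|_\Gamma$ lies
between two positive multiples of $\nu$. By \eqref{eq:szego},
Theorem~\ref{thm:op} applies to $K$ and $\mu$.

Let $D_0=\sqrt{2\pi\psi'}$, with $D_0(\infty)>0$. Then
\begin{equation}\label{eq:Unorm}
\|f\|_{\CH(U)}^2=r\int\big|D_0\cdot f\circ\psi\big|^2(re^{i\theta})\,dm.
\end{equation}
Define $\kappa$ and the coefficients $a_j$ by
\begin{equation}\label{eq:kappa}
\kappa=\frac{D(\infty)^2}{D_0(\infty)^2},\qquad
\frac{D(w)}{D_0(w)}=\sqrt\kappa\,\exp\sum_{j\ge1}a_jw^{-j}\quad(|w|>1),
\end{equation}
and put
\[
Z(w)=\exp\sum_{j\ge1}\frac{\bar a_jw^j-a_jw^{-j}}{\rho^j-1}.
\]
This function is analytic in $\rho^{-1}<|w|<\rho$. Comparing real parts of the
exponents, we see that
\begin{equation}\label{eq:Z}
|Z|=1\text{ on }|w|=1,\qquad\kappa|ZD_0/D|^2=1\text{ on }|w|=r.
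\end{equation}
The function $\sigma$ of the theorem is
\begin{equation}\label{eq:sigma}
\sigma(z)=\frac{|\Psi'(z)|}{2\pi|\Psi(z)|}\cdot
\kappa\Big|\frac{Z(w)D_0(w)}{D(w)}\Big|^2,\qquad w=r\Psi(z).
\end{equation}

For arc length, \eqref{eq:change} gives $W=2\pi|\psi'|$. If $\Gamma$ is also
Ahlfors regular, then $D=D_0$ by Lemma~\ref{lem:length}(b). Hence $\kappa=1$ and
$Z=1$, which gives the values stated in part (iii).

\subsection{Eigenvalues and eigenfunctions}

We now find coordinates in which both norms are diagonal up to compact
perturbations. For $t\in\{1,r\}$ let $L^2_t$ be the space $L^2(m)$ on the circle
$|w|=t$, and let $\CH_t$ be its subspace spanned by $w^j$, $j\ge0$. Define a
linear map $B$ by $Bw^j=P_j$. It is an isometry of $\CH_1$ into $L^2(\mu)$.

\begin{lemma}\label{lem:B}
The map $B$ is an isomorphism of $\CH_r$ onto $\CH(U)$, and
$x\mapsto(Bx)\circ\psi-x/D$ is a compact operator from $\CH_r$ to $L^2_r$.
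\end{lemma}

\begin{proof}
Write $H_j-1/D=\sum_{l\ge0}\delta_{j,l}w^{-l}$. By Theorem~\ref{thm:op} and
Cauchy's estimates on $|w|=\sqrt r$, we have $|\delta_{j,l}|\le\delta_jr^{l/2}$
with $\delta_j\to0$. The operator in question is the sum over $l\ge0$ of the
weighted shifts $w^j\mapsto\delta_{j,l}w^{j-l}$. These are compact and have
norms $O(r^{-l/2})$, so their sum is compact.

Since $D$ and $D_0$ are continuous and zero-free on $|w|=r$, it follows that
$B:\CH_r\to\CH(U)$ is bounded and has closed range. The range contains all
polynomials, so $B$ is onto. It is injective because
$\|Bx\|_\mu=\|x\|_{\CH_1}$.
\end{proof}

Let $T_Zx$ be the part of the Laurent series of $Zx$ with nonnegative powers.
Factor $Z=Z_-Z_+$ according to the negative and positive powers in its
exponent. Then $T_Z=T_{Z_-}T_{Z_+}$ is invertible on both $\CH_1$ and $\CH_r$,
with inverse $T_{1/Z_+}T_{1/Z_-}$. The map $x\mapsto Zx-T_Zx$ is compact from
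$\CH_t$ to $L^2_t$, as one sees by approximating $Z$ by Laurent polynomials.

Thus each $f\in\CH(U)$ has a unique representation
\begin{equation}\label{eq:coord}
f=BT_Z\sum_{j\ge0}y_j(w/r)^j,\qquad y\in\ell^2.
\end{equation}
Let $\Delta$ be the diagonal operator on $\ell^2$ with entries $r^{-j}$,
$j\ge0$. By Lemma~\ref{lem:B}, \eqref{eq:Unorm} and \eqref{eq:Z},
\begin{equation}\label{eq:forms}
\|f\|_\mu^2=(A_1\Delta y,\Delta y),\qquad
\|f\|_{\CH(U)}^2=\frac r\kappa\,(A_2y,y),
\end{equation}
where $A_1,A_2$ are positive and invertible, and $A_1-I$, $A_2-I$ are compact.

The first assertion of the next lemma is a known stability property of singular
numbers; cf.\ \cite[Ch.~V]{GK}.

\begin{lemma}\label{lem:pencil}
Let $t_0\ge t_1\ge\dots$ and $y^0,y^1,\dots$ be the eigenvalues and eigenvectors
of $\Delta A_1\Delta y=tA_2y$, with $(A_2y^n,y^j)=\delta_{nj}$. Then
$r^{2n}t_n\to1$. Moreover,
\[
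|y^n_{n+l}|\le C\min(1,r^l),\qquad|y^n_n|\to1,\qquad
y^n_{n+l}\to0\ \text{ for each fixed }l\ne0.
\]
\end{lemma}

\begin{proof}
Denote singular numbers by $s_0\ge s_1\ge\dots$. Let $Y$ be compact of infinite
rank, and let $A$ be invertible with $A-I$ compact. Let $Y_n$ be the sum of the
first $n$ terms of the Schmidt expansion of $Y$, and let $Q_n$ be the orthogonal
projection onto the closure of the range of $Y-Y_n$. Then $Q_n\to0$ strongly,
so $\|(A-I)Q_n\|\to0$, and
\[
s_n(AY)\le\|A(Y-Y_n)\|\le(1+o(1))\,s_n(Y).
\]
The same argument for $A^{-1}$ and $AY$ gives $s_n(AY)\sim s_n(Y)$. Taking
adjoints, we may also multiply on the right. Hence
$\sqrt{t_n}=s_n(A_1^{1/2}\Delta A_2^{-1/2})\sim r^{-n}$.

Put $x^n=r^n\Delta y^n$, so that $x^n_{n+l}=r^{-l}y^n_{n+l}$ and
$(A_1x^n,x^j)=r^{2n}t_n\delta_{nj}$. Both sequences $x^n$ and $y^n$ are bounded,
which gives the stated bound. By their orthogonality both tend weakly to zero.
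So $A_1x^n-x^n\to0$ and $A_2y^n-y^n\to0$ in norm, and $\|y^n\|\to1$. The
eigenvalue equation reads
\begin{equation}\label{eq:row}
r^{-l}(A_1x^n)_{n+l}=r^{2n}t_n\,(A_2y^n)_{n+l}.
\end{equation}
For fixed $l$ it gives $(r^{-2l}-1)y^n_{n+l}\to0$, so $y^n_{n+l}\to0$ if
$l\ne0$. By dominated convergence, $\sum_{l<0}|y^n_{n+l}|^2\to0$. By
\eqref{eq:row}, $|(A_2y^n)_{n+l}|\le Cr^{-l}$, so likewise
$\sum_{l>0}|(A_2y^n)_{n+l}|^2\to0$, and therefore
$\sum_{l>0}|y^n_{n+l}|^2\to0$. Hence $|y_n^n|\to1$.
\end{proof}

By \eqref{eq:forms}, $\lambda_{n+1}=(\kappa/r)t_n\sim\kappa r^{-2n-1}$. This is
the first formula in part (i). The corresponding unit eigenfunction
$f_n\in\CH(U)$ is given by \eqref{eq:coord} with $y=\sqrt{\kappa/r}\,y^n$.

Let $w=r\Psi(z)$, so that $1<|w|<r$, and let $Z_i$ be the Laurent coefficients
of $Z$. Write the value at $\psi(w)$ of the image of the $j$th monomial under
$BT_Z$ as $c_jw^j$. By Theorem~\ref{thm:op} and dominated convergence,
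\[
c_j=\sum_{i\ge-j}Z_iw^iH_{i+j}(w)\longrightarrow\frac{Z(w)}{D(w)}.
\]
The sequence $\min(1,r^l)|w/r|^l$ is summable over $l\in\ZZ$. So
Lemma~\ref{lem:pencil} gives
\[
\frac{|f_n(\psi(w))|}{|w/r|^n}
=\sqrt{\frac\kappa r}\ \Big|\sum_{l\ge-n}y^n_{n+l}\,(w/r)^l\,c_{n+l}\Big|
\longrightarrow\sqrt{\frac\kappa r}\ \Big|\frac{Z(w)}{D(w)}\Big|.
\]
We have $|\varphi_{n+1}(z)|^2=|f_n(\psi(w))|^2|\Xi'(z)|$, and
$|\Xi'(z)|=r|\Psi'(z)||D_0(w)|^2/2\pi$ by \eqref{eq:weld}. Therefore
$|\varphi_{n+1}(z)|^2\sim\sigma(z)|\Psi(z)|^{2n+1}$. Together with
\eqref{eq:gammaPsi} and $|\pi_n|^2=4\pi^2\lambda_n|\varphi_n(z)|^2$, this
proves part (i).

\subsection{The extrapolation error}

The series for $\Theta$ converges because $0<\gamma<1$, and
$\Theta(\rho t)=\rho^{\gamma-1}\Theta(t)$. So $\Theta(t)\simeq t^{\gamma-1}$ on
$(0,\infty)$, the minimum in \eqref{eq:Pi} is attained and positive, and
$\Pi(\rho s)=\Pi(s)$. The function $s^\gamma\Pi(s)$ is a minimum of affine
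functions, hence concave and continuous.

Insert part (i) into the series \eqref{eq:q}. Any fixed finite number of its
terms stays bounded as $\eta\to0$, and so does the sum of the terms of $\Theta$
with $j$ above any fixed number. Since $\Theta(t)\to\infty$ as $t\to0$, it
follows that
\[
q(\eta)\sim q_0(\eta):=\frac{\sigma(z)}\kappa\,\Theta\Big(\frac\eta\kappa\Big),
\qquad\eta\to0.
\]
The minima of $(\Ge^2+\eta)q(\eta)$ and $(\Ge^2+\eta)q_0(\eta)$ tend to zero
with $\Ge$. Since $\eta q$ and $\eta q_0$ are positive and increasing, the
minimizing values of $\eta$ also tend to zero. So the two minima are
asymptotically equal, and Lemma~\ref{lem:dual} gives
\[
E_z(\Ge)^2\sim\sigma(z)\min_{t>0}\Big(\frac{\Ge^2}\kappa+t\Big)\Theta(t)
=\sigma(z)\,\kappa^{-\gamma}\,\Pi(\Ge^2/\kappa)\,\Ge^{2\gamma}.
\]

It remains to show that $\Pi$ is not constant. The Cauchy--Schwarz inequality
gives $2(\Theta')^2\le\Theta\Theta''$, so $1/\Theta$ is concave. Given $t>0$,
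put $s=-(t\Theta)'(t)/\Theta'(t)>0$. The tangent line to $1/\Theta$ at $t$ is
$x\mapsto(s+x)/((s+t)\Theta(t))$. It lies above $1/\Theta$, which means that for
this $s$ the minimum in \eqref{eq:Pi} is attained at $t$. Consequently
\[
\Theta(t)=\max_{s>0}\frac{s^\gamma\,\Pi(s)}{s+t}\qquad\text{for every }t>0.
\]
If $\Pi$ were constant, $\Theta(t)$ would be a multiple of $t^{\gamma-1}$. This
is impossible, because $\Theta$ extends meromorphically to $\CC\setminus\{0\}$
with poles at the points $-\rho^j$, $j\in\ZZ+\frac12$. This proves part (ii) and
completes the proof of Theorem~\ref{thm:exact}.\qed

\begin{thebibliography}{99}

\bibitem{An} V.~Andrievskii. On Chebyshev polynomials in the complex plane.
\emph{Acta Math. Hungar.} 152 (2017). arXiv:1701.06202.

\bibitem{ABD} V.~V. Andrievskii, V.~I. Belyi and V.~K. Dzjadyk.
\emph{Conformal Invariants in Constructive Theory of Functions of Complex
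Variable}. World Federation Publishers, 1995.

\bibitem{AN} V.~Andrievskii and F.~Nazarov. On the Totik--Widom property for a
quasidisk. \emph{Constr. Approx.} 50 (2019). arXiv:1802.06948.

\bibitem{Ba} T.~Bayraktar. The Parreau--Widom constant and critical escape in
polynomial dynamics. arXiv:2612.01919.

\bibitem{Bu} B.~Buchecker. Szeg\H{o}'s theorem for Jordan arcs.
arXiv:2509.12445.

\bibitem{DT} L.~Demanet and A.~Townsend. Stable extrapolation of analytic
functions. \emph{Found. Comput. Math.} 19 (2019). arXiv:1605.09601.

\bibitem{Du} P.~L. Duren. \emph{Theory of $H^p$ Spaces}. Academic Press, 1970.

\bibitem{FM} S.~D. Fisher and C.~A. Micchelli. The $n$-width of sets of analytic
functions. \emph{Duke Math. J.} 47 (1980), 789--801.

\bibitem{GM} J.~B. Garnett and D.~E. Marshall. \emph{Harmonic Measure}.
Cambridge University Press, 2005.

\bibitem{GK} I.~C. Gohberg and M.~G. Krein. \emph{Introduction to the Theory of
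Linear Nonselfadjoint Operators}. American Mathematical Society, 1969.

\bibitem{GH} Y.~Grabovsky and N.~Hovsepyan. Optimal error estimates for analytic
continuation in the upper half-plane. \emph{Comm. Pure Appl. Math.} 74 (2021).
arXiv:1812.05715.

\bibitem{GH2} Y.~Grabovsky and N.~Hovsepyan. Explicit power laws in analytic
continuation problems via reproducing kernel Hilbert spaces. \emph{Inverse
Problems} 36 (2020). arXiv:1907.13325.

\bibitem{Pa} O.~G. Parfenov. Asymptotics of singular numbers of imbedding
operators for certain classes of analytic functions. \emph{Math. USSR-Sb.} 43
(1982), 563--571.

\bibitem{P72} Ch.~Pommerenke. Problems in complex function theory. \emph{Bull.
London Math. Soc.} 4 (1972), 354--366.

\bibitem{P75} Ch.~Pommerenke. \emph{Univalent Functions}. Vandenhoeck \&
Ruprecht, 1975.

\bibitem{Ru} O.~Rubin. Chebyshev polynomials in the complex plane and on the
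real line. arXiv:2411.14175.

\bibitem{Tr} L.~N. Trefethen. Quantifying the ill-conditioning of analytic
continuation. \emph{BIT} 60 (2020). arXiv:1908.11097.

\bibitem{Wa} J.~L. Walsh. \emph{Interpolation and Approximation by Rational
Functions in the Complex Domain}. 5th ed., American Mathematical Society, 1969.

\bibitem{W69} H.~Widom. Extremal polynomials associated with a system of curves
in the complex plane. \emph{Adv. Math.} 3 (1969), 127--232.

\bibitem{W72} H.~Widom. Rational approximation and $n$-dimensional diameter.
\emph{J. Approx. Theory} 5 (1972), 343--361.

\bibitem{Zi} M.~Zinsmeister. \emph{Domaines de Lavrentiev}. Publications
Math\'ematiques d'Orsay, 1985.

\end{thebibliography}
\end{document}
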